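\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gt}{\mathrm G_2}
\newcommand{\eps}{\epsilon}
\newcommand{\Lie}{\mathcal L}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Fix}{Fix}
\renewcommand{\theenumi}{\roman{enumi}}

\begin{document}

\title[$\Gt$--manifolds from special Lagrangians]{$\Gt$--manifolds from Calabi--Yau $3$-folds and special Lagrangians: circle collapse with unbounded curvature}
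\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Foscolo, Haskins and Nordstr\"om constructed complete $\Gt$--holonomy metrics on circle bundles over asymptotically conical Calabi--Yau $3$-folds. We extend their theorem to circle fibrations that degenerate along a compact embedded special Lagrangian $L$. The metrics collapse to the $3$-fold, or to its quotient by an antiholomorphic involution, while Taub--NUT and Atiyah--Hitchin spaces bubble off along $L$. In the presence of an involution the $3$-fold may also be compact. The hypotheses on the circle bundle are topological.

We obtain infinitely many asymptotically locally conical $\Gt$--manifolds whose circle action has fixed points, infinitely many of dihedral type, and compact $\Gt$--manifolds collapsing with both kinds of bubble. The analytic tool is a version of Joyce's perturbation theorem that exploits the slow variation of the geometry along $L$.
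\end{abstract}

\maketitle

\section{Introduction}

Let $B$ be an asymptotically conical (AC) Calabi--Yau $3$-fold with K\"ahler form $\omega$. Foscolo, Haskins and Nordstr\"om \cite[Theorem 1.1]{FHN1} proved that every circle bundle $M\to B$ with $c_1(M)\ne0$ and $c_1(M)\cup[\omega]=0$ carries complete metrics with restricted holonomy $\Gt$. These metrics are asymptotically locally conical (ALC) and collapse to $B$ with bounded curvature. Foscolo \cite{F2} extended the construction to Seifert bundles over orbifolds. In both results the circle action has no fixed points.

The duality between M theory and Type IIA string theory predicts a larger class of collapsing $\Gt$--metrics \cite{Sen,KM}. The circle should be allowed to degenerate over a special Lagrangian $L\subset B$, where the curvature blows up. Transverse to $L$ one should see a Taub--NUT space (a D6-brane) or an Atiyah--Hitchin space (an O6-plane). This extension is left open in \cite{FHN1}, and the simplest Atiyah--Hitchin case is again deferred in \cite{FHN3}. We prove it for compact embedded $L$.

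\subsubsection*{The main theorem}

\begin{definition}\label{def:config}
A \emph{cyclic configuration} consists of:
\begin{enumerate}
\item a Calabi--Yau $3$-fold $(B,\omega,\Omega)$ with holonomy $\mathrm{SU}(3)$, compact or AC;
\item a compact embedded special Lagrangian $L=\bigsqcup L_i$, calibrated by $\re\Omega$;
\item a principal circle bundle $M^\circ\to B\setminus L$.
\end{enumerate}
A \emph{dihedral configuration} has in addition an involution $\sigma$ of $B$ with
\[
\sigma^*\omega=-\omega,\qquad \sigma^*\Omega=\overline\Omega,\qquad \Fix(\sigma)\subset L=\sigma(L),
\]
and a lift of $\sigma$ to an involution $\hat\sigma$ of $M^\circ$ that reverses the circle action.

Let $k_i$ be the degree of $M^\circ$ on a $2$-sphere linking $L_i$, oriented as in \S\ref{ss:M}. We call $L_i$ an \emph{O6-component} if $\sigma$ fixes it pointwise, and a \emph{D6-component} otherwise. We require $k_i\ge1$ on D6-components, and $k_i\ge-4$ on O6-components, where $k_i$ is automatically even. If $k_i=-4$ we also require the double cover $\mathcal E_i\to L_i$ of \S\ref{ss:M} to be trivial. This is automatic when $H^1(L_i;\Z_2)=0$.
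\end{definition}

Each $L_i$ determines an ALF hyperk\"ahler space $X_i$. It is the Taub--NUT space for $k_i=1$, the Atiyah--Hitchin manifold for $k_i=-4$, the double cover of the latter for $k_i=-2$, and an orbifold otherwise. We complete $M^\circ$, or $M^\circ/\hat\sigma$, to a $7$-orbifold $M$ by gluing in $X_i$--bundles over the $L_i$. If every $k_i$ lies in $\{1,-2,-4\}$, then $M$ is a smooth manifold.

Since $L$ is Lagrangian, $\omega$ defines a class in $H^2(B,L;\R)$. Its product with $c_1(M^\circ)\in H^2(B\setminus L)$ lies in $H^4(B,L;\R)$. We write $c_1(M^\circ)\cup[\omega]$ for the image of this product in $H^4(B;\R)$.

\begin{theorem}\label{thm:main}
Consider a cyclic or dihedral configuration in which some $k_i$ is non-zero and
\begin{equation}\label{eq:top}
c_1(M^\circ)\cup[\omega]=0\in H^4(B;\R).
\end{equation}
Fix $\delta>0$. For all sufficiently small $\eps>0$ there is a complete torsion-free $\Gt$--structure $\varphi_\eps$ on $M$ whose metric $g_\eps$ has the following properties.
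\begin{enumerate}
\item The holonomy of $g_\eps$ is $\Gt$. In the cyclic case $\varphi_\eps$ is invariant under the circle action, whose fixed set is $L$.
\item There is a connection $\vartheta$ on $M^\circ$ such that $g_\eps=g_B+\eps^2\vartheta^2+O(\eps)$, with all derivatives, over compact subsets of $B\setminus L$. As $\eps\to0$, $(M,g_\eps)$ converges to $B$, or to $B/\sigma$, in the pointed Gromov--Hausdorff sense.
\item Based at a point in the core of the $X_i$--bundle, $(M,\eps^{-2}g_\eps)$ converges smoothly to $\R^3\times X_i$.
\item If $B$ is AC with rate $\mu<0$ and asymptotic cone $(\mathrm C,g_{\mathrm C})$, then $g_\eps$ is ALC. On the end of $M^\circ$,
\[
g_\eps=g_{\mathrm C}+\eps^2\vartheta_\infty^2+O\bigl(s^{\max\{\mu,-1+\delta\}}\bigr),
\]
with corresponding decay of all derivatives. Here $s$ is the radius function and $\vartheta_\infty$ is a connection pulled back from the link.
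\end{enumerate}
\end{theorem}

Nothing is assumed about the geometry or the rigidity of $L$. The proof also applies when $L=\emptyset$, except for the holonomy statement. In the cyclic case it then gives the existence part of \cite[Theorem 1.1]{FHN1}, with rate $-1+\delta$ in place of $-1$.

\subsubsection*{Consequences of the main theorem}
As far as we know, the only earlier ALC $\Gt$--manifolds in which the collapsing circle has fixed points are the cohomogeneity one $\mathbb B_7$ family on $S^3\times\R^4$ \cite{BGGG,Bog} and its quotients. For dihedral ends, a family on $S^3\times\mathcal O_{\mathbb P^1}(-4)$ was predicted in \cite{Hori} and constructed far from the collapsed limit in \cite[Theorem A]{FHN3}.

\begin{corollary}\label{cor:main}
For every $n\ge1$ there are families of smooth simply connected complete ALC manifolds with holonomy $\Gt$
\begin{enumerate}
\item of cyclic type, with $b_2=2n-2$, whose circle action fixes a $3$-sphere;
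\item of dihedral type, with $b_2=n$.
\end{enumerate}
There are also smooth compact manifolds with holonomy $\Gt$ that collapse to some $B/\sigma$, with both Taub--NUT spaces and double covers of the Atiyah--Hitchin manifold as bubbles.
\end{corollary}

For $n=1$, part (ii) gives metrics on $S^3\times\mathcal O_{\mathbb P^1}(-4)$ with the collapsing behaviour expected in \cite{FHN3}. We do not prove that they are connected to the family constructed there.

\subsubsection*{Construction of an approximate solution}
As in \cite{FHN1}, we first linearise the Apostolov--Salamon equations \cite{AS} for circle-invariant torsion-free $\Gt$--structures, now with a Dirac singularity along $L$. The solution is encoded in a single $3$-form whose Laplacian is the current of $L$. Such forms appear in Hitchin's lectures \cite{Hi} and in work on the backreaction of O6-planes \cite{Ju,MPQT}. Dirac monopoles along special Lagrangians are studied in \cite{Ol,Li}.

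We then glue in the ALF spaces. This step is modelled on the $4$-dimensional constructions of Sen, Foscolo and Schroers--Singer \cite{Sen,F1,SS}, and on the gluing of Eguchi--Hanson spaces along an associative submanifold by Joyce and Karigiannis \cite{JK}. The resulting error has $L^2$--norm $O(\eps^{5/2})$.

\subsubsection*{Perturbation to a torsion-free $\Gt$--structure}
Joyce's existence theorem, in the form used in \cite{JK}, needs an error smaller than $\eps^{7/2}$. We keep Joyce's equation \cite[\S10.3]{Joyce} but change the norms. The $L^2$--projection onto exact forms commutes, up to bounded terms, with Lie derivatives along any vector field that deforms the metric at a bounded rate. Unit vector fields along $L$ have this property. The Sobolev inequality therefore loses only a factor $\eps^{-2}$, from the four transverse directions, and $\eps^{5/2}$ is small enough. No Fredholm theory on $M$ is needed.

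Commuting tangential vector fields through a projection is a familiar device in fluid mechanics, see for example \cite{MR}. Platt \cite{Platt} improved Joyce's estimates in a different way, using weighted H\"older spaces.

\subsubsection*{Further extensions}
We do not treat special Lagrangians that are non-compact, singular or intersecting, nor orbifold bases $B$.

\subsection*{Organisation}
Section \ref{sec:prelim} fixes conventions and defines $M$. Section \ref{sec:linear} solves the linearised equations, and Section \ref{sec:approx} constructs the approximate solution. Section \ref{sec:pert} contains the perturbation theorem. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}, and Corollary \ref{cor:main} in Section \ref{sec:examples}.

\section{Preliminaries on $\Gt$--structures, ALF spaces and special Lagrangians}\label{sec:prelim}

Throughout, $(abc)$ is a cyclic permutation of $(123)$ and $\delta\in(0,\frac18)$ is small. We often omit wedge signs between coframe elements. The Laplacian is $\Delta=dd^*+d^*d$.

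\subsection{$\Gt$--structures}
For a positive $3$-form $\varphi$ write $\Theta(\varphi)=*_\varphi\varphi$. We use the following facts from \cite[\S10.3]{Joyce} and \cite{Br2}. For small $\rho$,
\begin{equation}\label{eq:Theta}
\Theta(\varphi+\rho)=\Theta(\varphi)+*\bigl(\tfrac43\pi_1\rho+\pi_7\rho-\pi_{27}\rho\bigr)+N(\rho),
\end{equation}
where $N$ is smooth and vanishes to second order. For a $1$-form $\alpha$ and a $2$-form $\beta$,
\begin{equation}\label{eq:alg}
\alpha\wedge\Theta(\varphi)\in\Lambda^5_7,\qquad|\alpha\wedge\Theta(\varphi)|^2=3|\alpha|^2,\qquad\beta\wedge\varphi=*(2\pi_7\beta-\pi_{14}\beta).
\end{equation}
If $d\varphi=0$, then $\pi_7d\Theta(\varphi)=0$. If $\varphi$ is torsion-free, then $\Delta$ commutes with the type decomposition, and
\begin{equation}\label{eq:14}
\pi_1d\beta=0,\qquad|\pi_7d\beta|\le C|d^*\beta|\qquad\text{for }\beta\in\Omega^2_{14}.
\end{equation}

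Our model $\mathrm{SU}(3)$--structure is $\omega=\sum dx_a\wedge dy_a$, $\Omega=\bigwedge(dx_a+i\,dy_a)$, oriented by $\omega^3$. Given an $\mathrm{SU}(3)$--structure with metric $g_B$, a transverse $1$-form $\theta$ and a function $h>0$, the form $\varphi=\theta\wedge\omega+h^{3/4}\re\Omega$ satisfies \cite[\S3.1]{FHN1}
\begin{equation}\label{eq:AS}
\Theta(\varphi)=-h^{1/4}\theta\wedge\im\Omega+\tfrac12h\omega^2,\qquad g_\varphi=h^{1/2}g_B+h^{-1}\theta^2 .
\end{equation}
Let $\Lambda^3_{12}$ be the space of real primitive forms of type $(2,1)+(1,2)$. A variation $\rho\in\Lambda^3_{12}$ of $\re\Omega$ changes $\im\Omega$ by $-{*}\rho$. Linearising \eqref{eq:AS} at $\varphi_0=\theta\wedge\omega+\re\Omega$ therefore gives
\begin{equation}\label{eq:lin}
D\Theta_{\varphi_0}(h_1\re\Omega-G)=-\theta\wedge*G+\tfrac12h_1\omega^2\qquad\text{for }G\in\tfrac14h_1\re\Omega+\Lambda^3_{12}.
\end{equation}

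\subsection{The ALF models}
For $k\in\Z$ let $H_k\to\R^3\setminus0$ be the circle bundle with a connection $\vartheta_k$ of curvature $\frac k2\vol_{S^2}$. Put $r=|y|$ and $h^g=k/2r$. The Gibbons--Hawking forms
\[
\varpi^g_a=\vartheta_k\wedge dy_a+(1+h^g)\,dy_b\wedge dy_c
\]
are a hyperk\"ahler triple where $1+h^g>0$. Direct computation shows that $\varpi^g_a=d\lambda^g_a$ for
\[
\lambda^g_a=-y_a\vartheta_k+\tfrac12(1+2h^g)(y_b\,dy_c-y_c\,dy_b).
\]
These forms are invariant under the circle action, and under the lifts of $y\mapsto-y$ that send $\vartheta_k$ to $-\vartheta_k$. Those lifts are conjugate to each other under the circle action, and have square $(-1)^k$. For even $k$ fix one of them, $\iota$.

We use the following complete hyperk\"ahler orbifolds $(X,\varpi_a)$. Each comes with a group $K$ of fibre rotations that extend to symmetries of $(X,\varpi_a)$.
\begin{itemize}
\item \emph{D6, $k\ge1$.} $X$ is $H_k$ completed by a point, that is, Taub--NUT modulo $\Z_k$. Here $K=\mathrm U(1)$, and the lifts of $y\mapsto-y$ also extend.
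\item \emph{O6, $k\ge0$ even.} $X$ is the quotient by $\iota$ of the completion of $H_k$. Here $K=\{\pm1\}$.
\item \emph{O6, $k=-4,-2$.} $X$ is the Atiyah--Hitchin manifold, with $K$ trivial, or its simply connected double cover, with $K=\{\pm1\}$ the deck group. The end of $X$ is the end of $H_k/\iota$, and $\varpi_a-\varpi_a^g$ decays exponentially with all derivatives. An action of $\mathrm{SO}(3)$ rotates the $\varpi_a$. See \cite{AH}, \cite[\S3]{F1} and \cite[\S\S1--2]{SS}.
\end{itemize}
In every case $X$ is a finite quotient of a smooth ALF manifold $\tilde X$.

\begin{lemma}\label{lem:lambda}
The $\varpi_a$ have primitives $\lambda_a$ on $X$, invariant under these symmetries, such that $\lambda_a-\lambda^g_a$ decays exponentially with all derivatives.
\end{lemma}
\begin{proof}
The $\varpi_a$ are exact. For $k\ge0$ this is because $H^2(X;\R)=0$, and for $k<0$ because their classes are both fixed and rotated by $\mathrm{SO}(3)$. Radial integration from infinity gives an exponentially decaying primitive of $\varpi_a-\varpi^g_a$ on the end. The end has $b_1=0$, so the sum of this primitive and $\lambda_a^g$ differs from a global primitive by an exact form. Cut off that exact form and average.
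\end{proof}

We write $X_\eps$ for $X$ with $\varpi_a$ and $\lambda_a$ multiplied by $\eps^2$, and $y$ multiplied by $\eps$. In the formulas above this replaces $\vartheta_k$ by $\eps\vartheta_k$ and $h^g$ by $\eps h^g$. We regard the compact core of $X_\eps$ as part of the region $r\le R\eps$, where $R$ is a large fixed constant.

\subsection{The space $M$}\label{ss:M}
In the dihedral case $\sigma$ preserves the orientation of $L$. Oriented $3$-manifolds are parallelisable, so $L$ has an oriented orthonormal coframe $e^1,e^2,e^3$, invariant under $\sigma$. The equivariant Weinstein theorem identifies a neighbourhood of $L$ with a neighbourhood of $L\times0$ in $L\times\R^3$, in such a way that
\[
\omega=-d\bigl(\textstyle\sum y_ae^a\bigr),\qquad\partial_{y_a}=Je_a\text{ along }L,\qquad\sigma(x,y)=(\sigma x,-y).
\]
Linking spheres are oriented by $dy_{123}$. Let $\pi$ be the projection to $L$, and let $(\omega^g,\Omega^g)$ be the $\mathrm{SU}(3)$--structure with unitary coframe $e^a+i\,dy_a$. It agrees with $(\omega,\Omega)$ along $L$.

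Choose a connection $\vartheta'$ on $M^\circ$ whose curvature $F'$ is $\frac{k_i}2\vol_{S^2}$ plus a pull-back from $L_i$ near $L_i$, and has quadratic decay at infinity. By averaging, assume $\hat\sigma^*\vartheta'=-\vartheta'$.

For $x\in L_i$, consider the connection-preserving identifications of $H_{k_i}$ with $M^\circ$ over $\{x\}\times(\R^3\setminus0)$, for small $r$. They form a circle bundle $\mathcal E_i\to L_i$, and $\vartheta'=\vartheta_{k_i}+A$ for a connection $A$ on $\mathcal E_i$. On an O6-component the existence of $\hat\sigma$ forces $k_i$ to be even. There we keep only the identifications that take $\iota$ to $\hat\sigma$, so that $\mathcal E_i$ is a double cover and $A$ is flat. If $k_i=-4$ we trivialise this cover.

In all cases we obtain a principal $K$--bundle, and we set $\mathcal X_i=\mathcal E_i\times_KX_{i,\eps}$. Fix a small $r_0>0$. To define $M$, replace the part of $M^\circ$, or of $M^\circ/\hat\sigma$, lying over $\{r<r_0\}$ by the \emph{tubes} $\{r<r_0\}\subset\mathcal X_i$. In the dihedral case $\hat\sigma$ acts freely on the union of the D6 tubes, and we take the quotient. The diffeomorphism type of $M$ does not depend on $\eps$.

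The form $F'$ is locally integrable on $B$. As a current,
\[
dF'=2\pi\delta_L,\qquad\text{where }\delta_L=k_i\,\delta(y)\,dy_{123}\text{ near }L_i.
\]
Let $\chi$ be a cut-off function equal to $1$ near $L$. The form $\omega+d(\chi\sum y_ae^a)$ vanishes near $L$, and its product with $F'$ differs from $F'\wedge\omega$ by an exact current. So \eqref{eq:top} says that the current $F'\wedge\omega$ is exact.

\subsection{Forms with a singularity along $L$}
Near $L$, we write $u=O(r^\nu)$ if the components of $u$ satisfy $r^{|\beta|}|\partial_x^\alpha\partial_y^\beta u|\le C_{\alpha\beta}r^\nu$ for all $\alpha,\beta$.

\begin{lemma}\label{lem:poincare}
Let $u=O(r^\nu)$, with $\nu>-1$, be a closed form on a punctured neighbourhood of $L$. Then $u=\pi^*q+dv$, where $q$ is a closed form on $L$ and $v=O(r^{\nu+1})$. If $\nu>0$ or $\deg u>3$, then $q=0$. If $u$ is smooth across $L$, then $q=u|_L$.
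\end{lemma}
\begin{proof}
Let $m_t(x,y)=(x,ty)$ and $v=\int_0^1m_t^*(r\partial_r\lrcorner u)\,dt/t$. The integrand is $O((tr)^{\nu+1})$, so $v=O(r^{\nu+1})$ and $u-dv=\lim_{t\to0}m_t^*u$. The components of $m_t^*u$ that contain a factor $dy_a$ are $O(t^{\nu+1})$ for fixed $r$. The limit is thus a closed form with no such components, hence a pull-back from $L$. The remaining claims follow from this description of $q$.
\end{proof}

Let $I^m$ be the space of currents that are smooth off $L$, and locally of the form $\int e^{iy\cdot\xi}p(x,\xi)\,d\xi$ modulo smooth forms, with $p$ a symbol of order $m$. We need the following properties of these conormal distributions \cite[\S18.2]{Ho}.
\begin{itemize}
\item $\partial_x$ preserves $I^m$, $\partial_y$ raises the order by one, and multiplication by $y$ lowers it by one.
\item If $\Delta u\in I^m$, then $u\in I^{m-2}$.
\item Forms whose coefficients are smooth off $L$ and homogeneous in $y$ of degree $-j$, with $j=1,2$, lie in $I^{j-3}$.
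\item Elements of $I^{-3}$ grow at most logarithmically, as do their derivatives along vector fields tangent to $L$. In particular they are $O(r^{-\delta})$.
\end{itemize}

\section{The linearised Apostolov--Salamon equations with Dirac singularities}\label{sec:linear}

\subsection{Analysis on $B$}
The fundamental group of $B$ is finite; for the AC case see \cite[\S5.2]{FHN1}. Since $B$ has at most one end, $H^1(B;\R)=H^5(B;\R)=0$. When $B$ is AC, let $s\ge1$ be a radius function. A form or current has \emph{rate} $\nu$, written $u=O(s^\nu)$, if outside a compact set it is smooth and satisfies $s^j|\nabla^ju|\le C_js^\nu$ for all $j$.

\begin{lemma}\label{lem:AC}
Let $B$ be AC.
\begin{enumerate}
\item Harmonic functions and $1$-forms of negative rate vanish. On functions and $1$-forms, $\Delta$ is an isomorphism from rate $\nu$ to rate $\nu-2$ whenever $-4<\nu<0$.
\item Let $\nu$ lie outside a discrete set. A form of rate $\nu-2$ equals $\Delta u$ with $u$ of rate $\nu$ if and only if it is orthogonal to the harmonic forms of rate $-4-\nu$. Without this condition, the equation can still be solved outside a fixed compact set, with estimates.
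\item An exact $p$-form of rate $\nu>-p$ has a primitive of rate $\nu+1$.
\end{enumerate}
The same statements hold for currents.
\end{lemma}
\begin{proof}
Part (ii) is the Fredholm theory recalled in \cite[Appendix B]{FHN1}. Its last sentence holds because compactly supported forms span a complement of the image.

The vanishing in (i) follows from the Bochner formula and the maximum principle. By (ii), $\Delta$ is then invertible for generic $\nu\in(-4,0)$. The index does not jump in this interval, so it contains no indicial roots.

For (iii), restrict a primitive to a large level set of $s$ and integrate radially outwards. The result has rate $\nu+1$ and differs from the given primitive by an exact form on the end, which we cut off. Finally, a local parametrix reduces the case of currents to that of smooth forms.
\end{proof}

\begin{lemma}\label{lem:G}
Let $G$ be a $3$-form or current on $B$ with $G\wedge\omega=0$, $G\wedge\re\Omega=0$ and $d^*G=0$. Put $h=\langle G,\re\Omega\rangle$ and $F=-{*}dG$. Then
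\[
*F+F\wedge\omega+dh\wedge\re\Omega=0,\qquad F\wedge\im\Omega=\tfrac12dh\wedge\omega^2 .
\]
\end{lemma}
\begin{proof}
We have $G=\frac h8(\Omega+\overline\Omega)+G^{2,1}+G^{1,2}$ with $G^{2,1}$ primitive. Since $*\Omega=-i\Omega$ and $*G^{2,1}=iG^{2,1}$, the $(3,1)$--part of $d{*}G=0$ reads $\partial G^{2,1}=\frac18\bar\partial h\wedge\Omega$. Hence the $(3,1)+(1,3)$--part of $dG$ is $\frac12dh\wedge\re\Omega$.

As $dG\wedge\omega=0$, the form $F$ is primitive. Write $F=F_6+F_8$, with $F_8$ of type $(1,1)$ and $F_6$ of type $(2,0)+(0,2)$. Then $*F_8=-F_8\wedge\omega$ and $F_6\wedge\omega=*F_6=-\frac12dh\wedge\re\Omega$. This gives the first identity. For the second it suffices, by $\mathrm{SU}(3)$--equivariance, to take $dh=dy_1$. Then $F_6=\frac12(dx_{23}-dy_{23})$, and both sides equal $-dy_1\,dx_{23}\,dy_{23}$.
\end{proof}

\subsection{The first-order solution}
Near $L_i$ put $h^g=k_i/2r$ and
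\[
P^g=-h^g\textstyle\sum e^a\,dy_b\,dy_c,\qquad Q^g=-h^g\,dy_{123}=-d\bigl(\tfrac{k_i}4r^2\vol_{S^2}\bigr).
\]

\begin{prop}\label{prop:linear}
Assume \eqref{eq:top}. There are a connection $\vartheta=\vartheta'+\gamma$ on $M^\circ$, with curvature $F$, a function $h_1$ and $3$-forms $P_1,Q_1$ on $B\setminus L$ with the following properties.
\begin{enumerate}
\item $dP_1=-F\wedge\omega$, $\ dQ_1=0$ and $F\wedge\im\Omega=\frac12dh_1\wedge\omega^2$.
\item $D\Theta_{\varphi_0}(P_1)=-\theta\wedge Q_1+\frac12h_1\omega^2$, where $\varphi_0=\theta\wedge\omega+\re\Omega$. The variation $P_1$ changes the squared length of the circle direction by $-h_1$.
\item Near $L$, the forms $\gamma$, $h_1-h^g$ and $P_1-P^g$ are $O(r^{-\delta})$, and $Q_1=Q^g+d\zeta_1$ with $\zeta_1=O(r^{1-\delta})$.
\item If $B$ is AC, then $F$ has rate $-2$, and $h_1,P_1,Q_1$ have rate $-1+\delta$.
\end{enumerate}
In the dihedral case $\vartheta$ and $Q_1$ are odd, and $h_1$ and $P_1$ are even.
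\end{prop}
\begin{proof}
All the equations below are linear, so the parities can be arranged by averaging. When $B$ is compact, ignore the rates and use Hodge theory in place of Lemma \ref{lem:AC}.

\emph{Step 1: the connection.} Solve $\Delta\gamma=-d^*F'$ with $\gamma$ of rate $-1$. Then $d^*\gamma$ is harmonic, and it decays or has mean zero, so it vanishes. Thus $F=F'+d\gamma$ satisfies
\[
d^*F=0,\qquad dF=2\pi\delta_L .
\]
Near $L$ we have $F'\in I^{-1}$. The part of $d^*$ that raises the order is the flat codifferential of $\R^3$, which kills $\vol_{S^2}$. So $d^*F'\in I^{-1}$ and $\gamma\in I^{-3}$.

\emph{Step 2: $*F$ is exact.} We have $*\delta_L=k_i\delta(y)e^{123}$ near $L_i$. Because $L$ is a closed special Lagrangian, this current satisfies the hypotheses of Lemma \ref{lem:G}. Solve $\Delta h=2\pi\langle*\delta_L,\re\Omega\rangle$, with $h$ of rate $-1$. On compact $B$ this is possible because $\delta_L$ is exact and $\re\Omega$ is closed. Put
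\[
\Xi=*F+F\wedge\omega+dh\wedge\re\Omega .
\]
Since $\Delta F=-2\pi{*}d{*}\delta_L$, Lemma \ref{lem:G} applied to $*\delta_L$ gives $\Delta\Xi=0$. The form $*\Xi$ has no primitive $(1,1)$--part, so $\Xi$ is equivalent to a harmonic function and a harmonic $1$-form. In the AC case it vanishes. In the compact case it is a constant multiple of $\omega^2$, and $\int\Xi\wedge\omega=\frac32\int F\wedge\omega^2=0$ by \eqref{eq:top}. So $\Xi=0$ in both cases. By \eqref{eq:top} again, $*F$ is exact, and it has a primitive of rate $-1$.

\emph{Step 3: the Green form.} Integration by parts shows that harmonic $2$-forms of rate $-4-\delta$ are closed. A second integration by parts, using the primitive of $*F$, shows that they are orthogonal to $F$. Hence $F=\Delta\upsilon$ with $\upsilon$ of rate $\delta$. The $1$-form $d^*\upsilon$ is harmonic of negative rate, so it vanishes. Put $G=*d\upsilon$. Then $G$ has rate $-1+\delta$, $*G$ is exact, and
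\[
-{*}dG=F,\qquad\Delta G=2\pi{*}\delta_L .
\]
It follows that $G\wedge\omega$ and $G\wedge\re\Omega$ are harmonic. They vanish: in the compact case use $b_1(B)=0$ and the orthogonality of the coexact form $G$ to $\im\Omega$. Define
\[
h_1=\langle G,\re\Omega\rangle,\qquad P_1=h_1\re\Omega-G,\qquad Q_1=*G .
\]
Lemma \ref{lem:G} gives (i), and \eqref{eq:AS} and \eqref{eq:lin} give (ii). Part (iv) holds by construction.

Near $L$ we have $h^ge^{123}\in I^{-2}$ and $\Delta(h^ge^{123})-2\pi{*}\delta_L\in I^{-1}$. So $G-h^ge^{123}\in I^{-3}$. It follows that $h_1-h^g$, $P_1-P^g$ and $Q_1-Q^g$ are $O(r^{-\delta})$.

\emph{Step 4: keeping $L$ special Lagrangian.} Lemma \ref{lem:poincare} gives $Q_1-Q^g=\pi^*q+d\zeta_1$. Both $Q_1$ and $Q^g$ are exact on the punctured neighbourhood, so $q$ is exact on $L$. Solve $(\Delta_Lf)\,e^{123}=-q$, and extend $f$ to a function supported near $L$. Define $Z$ by $Z\lrcorner\omega=df$. Then $(Z\lrcorner\im\Omega)|_L=-{*_L}df$, so $(\Lie_Z\im\Omega)|_L=-q$.

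Now add $\Lie_Z\re\Omega$ to $P_1$ and $\Lie_Z\im\Omega$ to $Q_1$. This replaces $q$ by $0$, which proves (iii). The added forms are smooth, closed and compactly supported. They are the variation induced by a symplectic vector field on $B$, so (i), (ii) and (iv) still hold.
\end{proof}

\section{Approximate solutions}\label{sec:approx}

From now on $\theta=\eps\vartheta$ and $\theta'=\eps\vartheta'$. In the dihedral case every form constructed below is invariant under $\hat\sigma$, after averaging where a choice is made.

\subsection{Boxes}\label{ss:boxes}
Let $s$ be a positive function on $M$ that is comparable to $r+\eps$ on the tubes, and to the radius function elsewhere (to $1$ if $B$ is compact). We use the following \emph{boxes}. On each of them $s$ is comparable to a constant, also written $s$.

Over a small coordinate ball in $L_i$, with coordinate $x$, the bundle $\mathcal X_i$ is finitely covered by the product of that ball with $\tilde X_\eps$. A box there is the product of the ball with one of two kinds of set. The first kind is one of finitely many coordinate balls of radius about $\eps$ covering the core. The second is a set $U\times S^1$ in the end of $\tilde X_\eps$, where $U\subset\R^3$ is a ball of radius about $s$. In the region $r\ge r_0/4$ and beyond, a box is a set $U\times S^1$, where $U\subset B$ is a coordinate ball of radius about $s$, and there is no coordinate $x$.

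The circle factors have length about $\eps$. On them we use a coordinate $t$ in which the rescaled connection form is $dt+O(\eps/s)$. Write $z$ for all the coordinates other than $x$. For a tensor $u$, the notation $u=O(w)$ now means that its components satisfy
\[
|\partial_x^\alpha(s\partial_z)^\beta u|\le C_{\alpha\beta}\,w\qquad\text{for all }\alpha,\beta,
\]
with constants independent of $\eps$ and of the box. For forms pulled back from $B$ to the region $r\ge R\eps$, this agrees with the earlier notation.

\subsection{The local model}
A $K$--invariant form $u$ on $X_\eps$ extends to $\mathcal X_i$ as $u+A\wedge\xi\lrcorner u$. Here $\xi=O(\eps)$ generates the circle action, and the second term is absent when $K$ is finite. This extension commutes with $d$ up to the term $dA\wedge\xi\lrcorner u$. Set
\[
\varphi^X=e^{123}-\textstyle\sum e^a\wedge\varpi_a,\qquad\psi^X=\tfrac12\varpi_1^2-\sum e^{bc}\wedge\varpi_a .
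\]
At each point $\varphi^X$ is the product $\Gt$--structure of $\R^3\times X$, so $\Theta(\varphi^X)=\psi^X$. Define closed forms $\varphi_\inn=e^{123}+d\beta$ and $\psi_\inn=d\kappa$ by
\[
\beta=\textstyle\sum e^a\wedge\lambda_a,\qquad\kappa=\tfrac12\lambda_1\wedge\varpi_1-\sum e^{bc}\wedge\lambda_a .
\]
Since $\lambda_a=O(s)$, we have
\begin{equation}\label{eq:in}
\varphi_\inn=\varphi^X+O(s),\qquad\psi_\inn=\psi^X+O(s).
\end{equation}
For $r\ge R\eps$, let $\varphi^g,\psi^g,\beta^g,\kappa^g,\varphi^g_\inn,\psi^g_\inn$ be the same expressions formed from $\varpi^g_a$ and $\lambda^g_a$. Explicitly,
\begin{equation}\label{eq:GH}
\begin{aligned}
\varphi^g&=\theta'\wedge\omega^g+\re\Omega^g+\eps P^g,\\
\Theta(\varphi^g)=\psi^g&=-\theta'\wedge(\im\Omega^g+\eps Q^g)+\tfrac12(1+\eps h^g)(\omega^g)^2 .
\end{aligned}
\end{equation}
By Lemma \ref{lem:lambda}, $\beta-\beta^g$ and $\kappa-\kappa^g$ are $O(\eps e^{-cr/\eps})$ for some $c>0$.

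\subsection{Matching}
By Proposition \ref{prop:linear}(i), the form
\[
\varphi_\out=\theta\wedge\omega+\re\Omega+\eps P_1
\]
is closed. If $Y$ is a $4$-form on $B\setminus L$ with $dY=F\wedge Q_1$, then
\[
\psi_\out=-\theta\wedge(\im\Omega+\eps Q_1)+\tfrac12(1+\eps h_1)\omega^2+\eps^2Y
\]
is closed as well.

\begin{lemma}\label{lem:match}
There is such a form $Y$, independent of $\eps$, which is $O(r^{-1-\delta})$ near $L$ and has rate $-2+\delta$. After shrinking $r_0$, on $R\eps\le r\le r_0$ we have
\[
\varphi_\out=\varphi^g_\inn+\eps\pi^*q+d\eta,\qquad\psi_\out=\psi^g_\inn+d\eta',
\]
where $q$ is a fixed $3$-form on $L$, and $\eta,\eta'=O(r^2+\eps r^{1-\delta})$.
\end{lemma}
\begin{proof}
Write circle-invariant forms as $\theta'\wedge u+v$, with $u$ and $v$ pulled back from $B$. For $\beta^g$ we have $u=\sum y_ae^a$, and $v$ is affine in $\eps$. For $\kappa^g$, both $u$ and $v$ are affine in $\eps$. Since $d(\theta'\wedge u)=-\theta'\wedge du+\eps F'\wedge u$, the form $\varphi^g_\inn$ has $\theta'$--component exactly $\omega$, and $\psi^g_\inn$ has closed $\theta'$--component. Moreover
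\[
\varphi^g_\inn-\varphi^g=\textstyle\sum de^a\wedge\lambda^g_a+dA\wedge\xi\lrcorner\beta^g,\qquad
\psi^g_\inn-\psi^g=-\sum d(e^{bc})\wedge\lambda_a^g+dA\wedge\xi\lrcorner\kappa^g .
\]
These are polynomials in $\eps$, of degree at most $1$ and $2$ respectively. Their constant coefficients are $O(r)$ and their other coefficients are $O(1)$. Their $\theta'$--components do not depend on $\eps$.

Substitute $\theta'=\theta-\eps\gamma$, and use \eqref{eq:GH} and Proposition \ref{prop:linear}(iii). We obtain
\[
\varphi_\out-\varphi^g_\inn=\alpha_0+\eps\alpha_1,\qquad
\psi^g_\inn=-\theta\wedge(Q_0+\eps Q^g)+C_0+\eps C_1+\eps^2C_2 .
\]
Here all coefficients are $\eps$--independent forms on $B\setminus L$, the forms $\alpha_0,\alpha_1,Q_0$ are closed, and
\begin{gather*}
\alpha_0,\quad\im\Omega-Q_0,\quad\tfrac12\omega^2-C_0\ =\ O(r),\\
\alpha_1,\quad\tfrac12h_1\omega^2-C_1\ =\ O(r^{-\delta}),\qquad C_2=O(r^{-1-\delta}).
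\end{gather*}
Lemma \ref{lem:poincare}, applied to $\alpha_0$ and $\alpha_1$, gives $q$ and $\eta$.

The same lemma gives $\zeta_0=O(r^2)$ with $d\zeta_0=\im\Omega-Q_0$. Put $\zeta=\zeta_0+\eps\zeta_1$ and $Y_L=C_2+F\wedge\zeta_1=O(r^{-1-\delta})$. Then
\[
\psi^g_\inn+d(\theta\wedge\zeta)=-\theta\wedge(\im\Omega+\eps Q_1)+C_0+\eps(C_1+F\wedge\zeta_0)+\eps^2Y_L .
\]
This form is closed for every $\eps$. Therefore
\[
dC_0=0,\qquad d(C_1+F\wedge\zeta_0)=F\wedge\im\Omega=d(\tfrac12h_1\omega^2),\qquad dY_L=F\wedge Q_1 .
\]
So the $4$-forms $\frac12\omega^2-C_0$ and $\frac12h_1\omega^2-C_1-F\wedge\zeta_0$ are closed. By Lemma \ref{lem:poincare} they have primitives $v_0=O(r^2)$ and $v_1=O(r^{1-\delta})$. Set $\eta'=\theta\wedge\zeta+v_0+\eps v_1$. This proves the second identity wherever $Y=Y_L$.

It remains to extend $Y_L$. Let $\chi$ be a cut-off function equal to $1$ near $L$. The $5$-form $F\wedge Q_1-d(\chi Y_L)$ is smooth and closed on $B$, vanishes near $L$, and has rate $-3+\delta$. Since $H^5(B;\R)=0$, it equals $dY'$ with $Y'$ of rate $-2+\delta$. Near $L$ the $4$-form $Y'$ is closed, hence exact, so we may arrange that it vanishes there. Take $Y=\chi Y_L+Y'$.
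\end{proof}

\subsection{The glued structure}
\begin{prop}\label{prop:approx}
For small $\eps$ there are a closed $\Gt$--structure $\varphi$ and a closed $4$-form $\psi$ on $M$, circle-invariant in the cyclic case, with the following properties. Write $E=\Theta(\varphi)-\psi$.
\begin{enumerate}
\item On the tubes, $\varphi=\varphi^X+O(s+\eps s^{-\delta})$ and $E=O(\eps^2s^{-1-\delta})$.
\item Outside any fixed neighbourhood of $L$, $\varphi=\varphi_\out+O(\eps^2s^{-2+2\delta})$ and $E=O(\eps^2s^{-4+4\delta})$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1: gluing.} Let $\chi_\eps$ be a function of $r/\eps$ that equals $0$ for $r\le R\eps$ and $1$ for $r\ge2R\eps$. Let $\chi_0(r)$ equal $1$ for $r\le r_0/2$ and $0$ for $r\ge r_0$. Define
\begin{align*}
\varphi&=\varphi_\inn+\eps\pi^*q+d(\chi_\eps\eta),&\psi&=\psi_\inn+d(\chi_\eps\eta')&&\text{for }r\le r_0/2,\\
\varphi&=\varphi_\out+d\bigl(\chi_0(\beta-\beta^g)\bigr),&\psi&=\psi_\out+d\bigl(\chi_0(\kappa-\kappa^g)\bigr)&&\text{for }r\ge2R\eps .
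\end{align*}
The two definitions agree on the overlap, by Lemma \ref{lem:match}. That lemma and \eqref{eq:in} show that $\varphi-\varphi^X$ and $\psi-\psi^X$ are $O(s+\eps s^{-\delta})$ on the tubes. In particular $\varphi$ is positive when $r_0$ and $\eps$ are small, and $E=O(\eps^{1-\delta})$ for $r\le2R\eps$. This is the required bound on that region.

\emph{Step 2: the error for $r\ge2R\eps$.} Let $\mathcal R(u,v)=\Theta(u+v)-\Theta(u)-D\Theta_u(v)$. By Proposition \ref{prop:linear}(ii),
\begin{equation}\label{eq:Eout}
\Theta(\varphi_\out)-\psi_\out=\mathcal R(\varphi_0,\eps P_1)-\eps^2Y .
\end{equation}
Away from $L$ this is $O(\eps^2s^{-2+2\delta})$.

Near $L$, put $\varphi_0^g=\theta\wedge\omega^g+\re\Omega^g$. The pointwise identity \eqref{eq:GH} holds equally with $\theta$ in place of $\theta'$, and it is affine in $h^g$. Hence $\mathcal R(\varphi_0^g,\eps P^g)=0$. Now $\mathcal R$ is smooth and vanishes to second order in $v$, and
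\[
\varphi_0-\varphi_0^g=O(r),\qquad\eps P_1=O(\eps/r),\qquad\eps(P_1-P^g)=O(\eps r^{-\delta}).
\]
For $R$ large, \eqref{eq:Eout} is therefore $O\bigl(r\cdot\eps^2r^{-2}+\eps r^{-\delta}\cdot\eps r^{-1}\bigr)=O(\eps^2r^{-1-\delta})$.

It remains to include $u=\varphi-\varphi_\out$ and $v=\psi-\psi_\out$, which are $O(e^{-cr/\eps})$. They are negligible for $r\ge r_0/2$. For $r\le r_0/2$ they equal $\varphi^X-\varphi^g$ and $\psi^X-\psi^g$ up to $O(\eps e^{-cr/\eps})$. So $\Theta(\varphi^g+u)-\Theta(\varphi^g)-v=O(\eps e^{-cr/\eps})$. Since $\varphi_\out-\varphi^g=O(r+\eps r^{-\delta})$, we get
\[
\Theta(\varphi_\out+u)-\Theta(\varphi_\out)-v=O\bigl((r+\eps r^{-\delta})e^{-cr/\eps}\bigr)=O(\eps^2r^{-1-\delta}).
\]
This proves (i), and it completes the proof when $B$ is compact.

\emph{Step 3: improving the decay.} Let $B$ be AC. Identify invariant forms on the end of $M^\circ$ with $t$--independent forms on $B\times\R$, by replacing $\theta$ with $dt$. Then $\varphi_0$ becomes the product torsion-free structure, and $\varphi=\varphi_0+O(\eps s^{-1+\delta})$. The exterior derivative becomes $d=d_0+\eps F\wedge\partial_t\lrcorner$, where $d_0$ is that of $B\times\R$ and $F=O(s^{-2})$. In this step $*$, $\Delta$ and the type decomposition refer to the product structure.

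Suppose that $E=O(\eps^2s^\nu)$, where $\nu$ is $-2+2\delta$ or $-3+3\delta$. We show how to replace $\nu$ by $\nu-1+\delta$. Since $\varphi$ is closed, $dE=d\Theta(\varphi)$ has no component of type $7$ with respect to $\varphi$. Hence $\pi_7d_0E=O(\eps^2s^{\nu-2+\delta})$.

Use Lemma \ref{lem:AC}(ii) to solve $\Delta w=E$ on the end, with $w=O(\eps^2s^{\nu+2})$. Put $\zeta=d_0^*w$ and $\eta=-{*}d_0w$. Then
\[
E=d_0\zeta+*d_0\eta,\qquad d_0^*\eta=0,\qquad\Delta\pi_7\eta=-{*}\pi_7d_0E=O(\eps^2s^{\nu-2+\delta}).
\]
The form $\pi_7\eta$ is equivalent to a decaying function and a decaying $1$-form on $B$. After cutting off, Lemma \ref{lem:AC}(i) gives $\pi_7\eta=O(\eps^2s^{\nu+\delta})$. Therefore $d_0^*\pi_{14}\eta=O(\eps^2s^{\nu-1+\delta})$. By \eqref{eq:14} and \eqref{eq:Theta},
\[
D\Theta_{\varphi_0}(d_0\eta)=-{*}d_0\eta+O(\eps^2s^{\nu-1+\delta}).
\]
Let $\chi$ be a cut-off function supported on the end and equal to $1$ near infinity. The pair $\varphi+d(\chi\eta)$, $\psi+d(\chi\zeta)$ then has error $O(\eps^2s^{\nu-1+\delta})$. Two such corrections give (ii).
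\end{proof}

\section{Perturbation to a torsion-free $\Gt$--structure}\label{sec:pert}

This section is independent of the previous two. Let $(M,\varphi)$ be a complete $7$-orbifold with a closed $\Gt$--structure, let $\psi$ be a closed $4$-form, and put $E=\Theta(\varphi)-\psi$. All of these may depend on $\eps$.

A \emph{cell} is a manifold $W$ with a local isomorphism of orbifolds $W\to M$, together with a set $\mathcal V_W$ of compactly supported vector fields on $W$. Fix a collection of cells. Assume that the maps $W\to M$ have uniformly bounded multiplicity, and that every point of $M$ has a preimage at which $\mathcal V_W$ spans the tangent space. For a word $I=(V_1,\dots,V_j)$ in $\mathcal V_W$ write $\Lie_I=\Lie_{V_1}\cdots\Lie_{V_j}$ and $|I|=j$. For a smooth form $u$ set
\[
\|u\|_m=\sup\bigl\{\|u\|_{L^2(M)},\ \|\Lie_Iu\|_{L^2(W)}\ :\ W\text{ a cell},\ 1\le|I|\le m\bigr\}.
\]

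\begin{theorem}\label{thm:pert}
Suppose there are numbers $S_\eps,e_\eps$ with $S_\eps e_\eps\to0$ as $\eps\to0$, and constants $C_m$ independent of $\eps$, such that for all $m$, all words $I$ (including the empty one) and all forms $u$,
\[
\textup{(a)}\ \ |\Lie_I\varphi|\le C_{|I|},\qquad
\textup{(b)}\ \ |\Lie_Iu|\le C_{|I|}S_\eps\|u\|_{|I|+4},\qquad
\textup{(c)}\ \ \|E\|_m\le C_me_\eps .
\]
Then for small $\eps$ there is a smooth closed $3$-form $\rho$ such that $\varphi+\rho$ is torsion-free and $\|\rho\|_m\le C'_me_\eps$ for all $m$. It is invariant under every diffeomorphism that preserves $\varphi$ and $\psi$.
\end{theorem}

Let $\Pi$ be the orthogonal projection of $L^2(\Lambda^3)$ onto the closure of $dC_c^\infty(\Lambda^2)$.

\begin{lemma}\label{lem:Pi}
If \textup{(a)} holds, then $\|\Pi u\|_m\le\|u\|_m+C_m\|u\|_{m-1}$ for all $m\ge1$.
\end{lemma}
\begin{proof}
Let $v=\Pi u$ and $w=u-v$. Then $dv=0$ and $d{*}w=0$, so $v$ is smooth by elliptic regularity. Let $I$ be a non-empty word. By Cartan's formula, $\Lie_Iv$ is the differential of a compactly supported form on $W$, and $\Lie_I{*}w$ is closed. Hence
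\[
\int_W\Lie_Iv\wedge\Lie_I{*}w=0 .
\]
The Hodge star is a $\mathrm{GL}(7)$--equivariant function of $\varphi$. So by (a), $\Lie_I{*}w-*\Lie_Iw$ is bounded pointwise by a constant times the sum of the $|\Lie_Jw|$ over proper subwords $J$ of $I$. Thus $|\langle\Lie_Iv,\Lie_Iw\rangle|\le C\|\Lie_Iv\|\,\|w\|_{|I|-1}$, and therefore
\[
\|\Lie_Iv\|\le\|\Lie_Iu\|+C\|w\|_{|I|-1}.
\]
The lemma follows by induction, starting from $\|\Pi u\|_{L^2}\le\|u\|_{L^2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pert}]
Write $S=S_\eps$ and $e=e_\eps$. Define $f$ and $\alpha$, linearly in $\rho$, by $\frac73{*}\pi_1\rho=f\Theta(\varphi)$ and $2{*}\pi_7\rho=\alpha\wedge\varphi$. Then \eqref{eq:Theta} becomes
\begin{equation}\label{eq:split}
\Theta(\varphi+\rho)=(1+f)\psi+\alpha\wedge\varphi+*\bigl(T(\rho)-\rho\bigr),\qquad T(\rho)=*\bigl((1+f)E+N(\rho)\bigr).
\end{equation}
Following Joyce, we solve $\rho=\Pi T(\rho)$, and then show that $f$ and $\alpha$ are closed.

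\emph{Step 1: the iteration.} Set $\rho_0=0$ and $\rho_{j+1}=\Pi T(\rho_j)$. The form $T(\rho)$ is an equivariant function of $(\varphi,E,\rho)$, so its Lie derivatives obey the chain rule. For small $|\rho|$, the form $\Lie_IT(\rho)$ is thus a sum of terms of two kinds. Those of the first kind are bounded by a constant times some $|\Lie_JE|$. Those of the second kind are bounded by a constant times a product of at least two factors $|\Lie_J\rho|$ or $|\Lie_JE|$, of total order at most $|I|$. At most one factor has order greater than $|I|/2$. We estimate a factor of highest order in $L^2$, and the others by (b).

If $\|\rho\|_8\le\Lambda e$ and $\Lambda Se\le1$, with $\Lambda\ge1$, this gives $\|T(\rho)\|_8\le C(1+\Lambda^2Se)\,e$. By Lemma \ref{lem:Pi}, for a fixed large $\Lambda$ and small $\eps$, all the $\rho_j$ satisfy $\|\rho_j\|_8\le\Lambda e$. In particular $|\rho_j|+|E|\le CSe$. Hence
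\[
\|\rho_{j+1}-\rho_j\|_{L^2}\le CSe\,\|\rho_j-\rho_{j-1}\|_{L^2},
\]
and the sequence converges in $L^2$.

Now let $m\ge9$, and suppose that $\|\rho_j\|_{m-1}\le C'_{m-1}e$ for all $j$. For $|I|=m$, the only term of $\Lie_IT(\rho_j)$ with $m$ derivatives of $\rho_j$ is $DT(\rho_j)\Lie_I\rho_j$. It is bounded by $CSe\,|\Lie_I\rho_j|$, with $C$ independent of $m$. The other terms have $L^2$--norm at most $C_me$, because $\lfloor m/2\rfloor+4\le m-1$. By Lemma \ref{lem:Pi},
\[
\|\rho_{j+1}\|_m\le\tfrac12\|\rho_j\|_m+C_me ,
\]
for a range of $\eps$ that does not depend on $m$. By induction $\|\rho_j\|_m\le C'_me$ for all $m$ and $j$. The limit $\rho$ is therefore smooth, closed and satisfies the same bounds. Its invariance is inherited from the $\rho_j$.

\emph{Step 2: the torsion vanishes.} Since $T(\rho)-\rho\in\ker\Pi$, the last term of \eqref{eq:split} is closed. So
\[
d\Theta(\varphi+\rho)=df\wedge\psi+d\alpha\wedge\varphi .
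\]
The left side has no component of type $7$ with respect to $\varphi+\rho$. Let $\tau=\sup(|\rho|+|E|)\le CSe$. By \eqref{eq:alg},
\[
\bigl|df\wedge\Theta(\varphi)+2{*}\pi_7d\alpha\bigr|\le C\tau\bigl(|df|+|d\alpha|\bigr).
\]
Squaring, and replacing $\Theta(\varphi)$ by $\psi$ in the cross term, gives
\[
\bigl(3|df|^2+4|\pi_7d\alpha|^2\bigr)\vol+4\,d\alpha\wedge df\wedge\psi\le C\tau\bigl(|df|^2+|d\alpha|^2\bigr)\vol .
\]
Also $|d\alpha|^2\vol=3|\pi_7d\alpha|^2\vol-d\alpha\wedge d\alpha\wedge\varphi$, by \eqref{eq:alg}. For small $\tau$ we conclude that
\[
\tfrac12\bigl(|df|^2+|d\alpha|^2\bigr)\vol\le-d\bigl(\alpha\wedge(4\,df\wedge\psi+d\alpha\wedge\varphi)\bigr).
\]
Multiply by $\chi^2$, with $\chi$ compactly supported, and integrate by parts. The Cauchy--Schwarz inequality gives
\[
\int\chi^2\bigl(|df|^2+|d\alpha|^2\bigr)\le C\int|d\chi|^2|\alpha|^2 .
\]
Since $M$ is complete and $\alpha\in L^2$, we can let $\chi\to1$ with $\sup|d\chi|\to0$. Thus $df=0$ and $d\alpha=0$, and so $d\Theta(\varphi+\rho)=0$.
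\end{proof}

\section{Existence of collapsed torsion-free $\Gt$--structures}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We apply Theorem \ref{thm:pert} to the pair $(\varphi,\psi)$ of Proposition \ref{prop:approx}. In every box the components of $\varphi$ are $O(1)$, and its metric is uniformly equivalent to the Euclidean one. This metric is complete.

\emph{The cells.} Near $L$, a cell is the product of a coordinate ball in $L$ with $\{r<r_0\}\subset\tilde X_\eps$. It carries two kinds of vector field. The first are the fields $\partial_{x_a}$, cut off at unit scale in $x$ and in $r$. The second are the fields $s\partial_z$ of each box, multiplied by a standard cut-off function of that box, independent of $t$ on circle factors. Away from $L$, the cells are the boxes, with the cut-off fields $s\partial_z$. We arrange that every point lies well inside a box on which all the relevant cut-offs equal $1$.

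Each of these fields is a combination of $\partial_x$ and $s\partial_z$ with coefficients $O(1)$, and its Jacobian matrix is $O(1)$. For the fields $\partial_{x_a}$ this is so because they are not cut off at any small scale. Hence Lie differentiation along them preserves every estimate $u=O(w)$. In particular (a) holds.

\emph{The Sobolev inequality.} Where the cut-offs equal $1$, the Lie derivatives simply differentiate components. Rescale a box to unit size, first unwrapping the circle if there is one, and apply the embedding $L^2_4\subset C^0$ in $\R^7$. This gives
\[
|\partial_x^\alpha(s\partial_z)^\beta u|\le C\,\vol(\text{box})^{-1/2}\,\|u\|_{|\alpha|+|\beta|+4}.
\]
A box has volume about $\eps s^3$ on the tubes, and about $\eps s^6$ elsewhere. So (b) holds with $S_\eps=\eps^{-2}$.

\emph{The error.} By Proposition \ref{prop:approx}, and because $\delta<\frac18$,
\[
\|E\|_m^2\le C_m\eps^5\Bigl(\int_0^{r_0}(r+\eps)^{-2\delta}\,dr+\int_1^\infty s^{-3+8\delta}\,ds\Bigr)\le C_m\eps^5 .
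\]
So (c) holds with $e_\eps=\eps^{5/2}$, and $S_\eps e_\eps=\eps^{1/2}\to0$.

We obtain a torsion-free $\Gt$--structure $\varphi_\eps=\varphi+\rho$, circle-invariant in the cyclic case. The Sobolev inequality gives
\begin{equation}\label{eq:rho}
\rho=O(\eps^2s^{-3/2})\ \text{ on the tubes},\qquad\rho=O(\eps^2s^{-3})\ \text{ elsewhere}.
\end{equation}
In particular $|\rho|\le C\eps^{1/2}$, so $g_\eps$ is complete.

\emph{The geometry.} On $\{r\le C\eps\}$ we have $\varphi_\eps=\varphi^X+O(\eps^{1/2})$, which proves (iii). Away from $L$,
\begin{equation}\label{eq:exp}
\varphi_\eps=\theta\wedge\omega+\re\Omega+\eps P_1+O(\eps^2s^{-2+2\delta}).
\end{equation}
This gives the estimate in (ii). On $\{r\ge\eps^{1/2}\}$ the metric is $(1+o(1))$--bi-Lipschitz to $g_B+\theta^2$. The complement fibres over $L$, or $L/\sigma$, by an almost Riemannian submersion whose fibres have diameter $O(\eps^{1/2})$. The Gromov--Hausdorff convergence follows.

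For (iv), identify the end of $M^\circ$ with a pull-back from the link by radial parallel transport. Since $F$ has rate $-2$, we have $\vartheta=\vartheta_\infty+O(s^{-1+\delta})$. Now use \eqref{eq:exp} and Proposition \ref{prop:linear}(iv).

\emph{The holonomy.} Some $k_i$ is non-zero, so $h_1$ is unbounded near $L$. Hence there is a ball $U\subset B\setminus L$ on which $\nabla^2h_1\neq0$. Lift $g_\eps$ to the universal cover $U\times\R$ of $M^\circ|_U$. By \eqref{eq:exp},
\[
g_\eps=g_B+dt^2+\eps g_1+O(\eps^2)
\]
with all derivatives. Here $g_1$ is independent of $t$, and $g_1(\partial_t,\partial_t)=-h_1$ by Proposition \ref{prop:linear}(ii).

Suppose that the holonomy is smaller than $\Gt$ along a sequence $\eps\to0$. By \cite[Lemma 1]{Br1} there are then unit parallel vector fields $v_\eps$ on $U\times\R$. A subsequence converges to a unit parallel field for $g_B+dt^2$. The metric $g_B$ is real analytic with holonomy $\mathrm{SU}(3)$, so the limit is $\pm\partial_t$.

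For $V,V'$ tangent to $U$ we have $\mathrm{Rm}_\eps(V,\partial_t,V',v_\eps)=0$. The product metric satisfies $\mathrm{Rm}_0(V,\partial_t,\cdot,\cdot)=0$. Dividing by $\eps$ and passing to the limit shows that the linearised curvature in the direction $g_1$ vanishes on $(V,\partial_t,V',\partial_t)$. But this component equals $\pm\frac12\nabla^2h_1(V,V')$, a contradiction. This proves (i).
\end{proof}

\section{Examples}\label{sec:examples}

We use the following observation twice. Let $\mathcal P$ be a circle bundle over $B\setminus L$. Then $\mathcal P\otimes\sigma^*\overline{\mathcal P}$ has a canonical involution $\hat\sigma$ as in Definition \ref{def:config}. Since $\sigma$ reverses the orientation of linking spheres, the degree of this bundle along $L_i$ is the sum of the degrees of $\mathcal P$ along $L_i$ and $\sigma(L_i)$.

\subsection{Asymptotically conical examples}
The following $3$-folds are asymptotic to cones already used in \cite[\S9.2]{FHN1}. We deform the cone before resolving it, so that a special Lagrangian sphere appears.

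\begin{prop}\label{prop:Bn}
For each $n\ge1$ there is a simply connected AC Calabi--Yau $3$-fold $B_n$ with holonomy $\mathrm{SU}(3)$, and an involution $\sigma$ as in Definition \ref{def:config}, such that $L=\Fix(\sigma)$ is a $3$-sphere and
\[
H_2(B_n;\Z)=\Z^{2n-2},\qquad H_3(B_n;\Z)=\Z[L],\qquad H_4(B_n;\Z)=0 .
\]
\end{prop}
\begin{proof}
Factor $z^{2n}+w^{2n}=\prod_{j=1}^n(z-\zeta_jw)(z-\bar\zeta_jw)$. The quadratic form $p=(z-\zeta_nw)(z-\bar\zeta_nw)$ is real and positive definite. For $j<n$ set
\[
f_j=z-\zeta_jw,\qquad f_n=1-p,\qquad f_{2n-j}=z-\bar\zeta_jw .
\]
Let $B_n$ be the standard small resolution of $\{xy=f_1\cdots f_{2n-1}\}\subset\C^4$; compare \cite{Katz}. It is covered by the smooth charts $U_j=\{u_jv_j=f_j(z,w)\}$, on which
\[
x=u_jf_1\cdots f_{j-1},\qquad y=v_jf_{j+1}\cdots f_{2n-1}.
\]
Consecutive charts are glued by $u_{j+1}v_j=1$. The intersection of any two charts lies in all the charts between them.

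We have $U_j\cong\C^3$ for $j\ne n$, $U_n\cong T^*S^3$, and $U_j\cap U_{j+1}\cong\C^*\times\C^2$. The theorems of van Kampen and Mayer--Vietoris show that $B_n$ is simply connected and has the stated homology, with $H_3$ generated by the zero section of $U_n$.

The map $\sigma(x,y,z,w)=(\bar y,\bar x,\bar z,\bar w)$ lifts to $B_n$. It sends $U_j$ to $U_{2n-j}$ by $(u,v)\mapsto(\bar v,\bar u)$. A fixed point therefore lies in $U_n$, and the fixed set is the zero section
\[
\{|u_n|^2+p(z,w)=1,\ z,w\in\R\}\cong S^3 .
\]
The holomorphic volume form $\Omega=i\,u_j^{-1}du_j\wedge dz\wedge dw$ satisfies $\sigma^*\Omega=\overline\Omega$.

For the metric we use \cite[Theorem A]{CH}. Let $\overline B$ be a compact K\"ahler orbifold with no singularities in codimension one. Let $D\supset\operatorname{Sing}\overline B$ be a suborbifold divisor with a positive K\"ahler--Einstein metric, such that $-K_{\overline B}$ is a multiple $qD$ with $q>1$ an integer. The theorem says that each K\"ahler class on $\overline B\setminus D$ contains a unique Ricci-flat K\"ahler metric asymptotic to the associated Calabi cone metric.

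Compactify $B_n$ by taking the closure of the hypersurface in $\mathbb P(n,n,1,1,1)$. This adds the divisor $D=\{xy+z^{2n}+w^{2n}=0\}\subset\mathbb P(n,n,1,1)$, and $-K_{\overline B}=3D$. The result is a projective orbifold, because the resolution is projective and there are only isolated quotient singularities along $D$. The divisor $D$ is K\"ahler--Einstein by \cite{CS}; see \cite[\S9.2]{FHN1}.

The K\"ahler--Einstein metrics on $D$ form a single orbit of $\operatorname{Aut}_0(D)$ \cite{BM,NS}. This orbit is a symmetric space of non-positive curvature on which $\sigma$ acts isometrically, so $\sigma$ fixes one of these metrics. Use that metric, and the K\"ahler class of $\omega'-\sigma^*\omega'$ for any K\"ahler form $\omega'$. Uniqueness then gives $\sigma^*\omega=-\omega$. Normalise $\Omega$ by a positive constant.

If the holonomy were smaller than $\mathrm{SU}(3)$, then $B_n$ would split off a line. Its curvature decays, so it would be flat. This contradicts $H_3\ne0$.
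\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}(i) and (ii)]
The group $H^3(B_n;\Z)$ is dual to $\Z[L]$, and $L\cdot L=0$. So the Poincar\'e dual of $L$ vanishes, and there is a circle bundle $\mathcal P\to B_n\setminus L$ of degree $1$ on the linking sphere. Condition \eqref{eq:top} is automatic, since $H^4(B_n;\R)=0$. For any bundle $M^\circ$ with $k\ne0$ we have
\[
H^2(B_n\setminus L;\R)=H^2(B_n;\R)\oplus\R\,c_1(M^\circ),
\]
so the Gysin sequence gives $H^2(M^\circ;\R)\cong H^2(B_n;\R)$. The group $\pi_1(M^\circ)$ is generated by the fibre.

For (i), ignore $\sigma$ and take $M^\circ=\mathcal P$. Then $M\setminus M^\circ=L$ has codimension $4$ and the fibre bounds a disc. So $M$ is simply connected, with $b_2(M)=2n-2$.

For (ii), take $M^\circ$ to be the dual of $\mathcal P\otimes\sigma^*\overline{\mathcal P}$, so that $k=-2$. The tube is $S^3\times X$, where $X$ is simply connected and $b_2(X)=1$. The fundamental group of $M^\circ/\hat\sigma$ is generated by that of the end of $X$, so $M$ is simply connected.

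The Lefschetz number of $\sigma$ equals $\chi(S^3)=0$, and $\sigma$ acts trivially on $H_3(B_n)$. Hence it has trace zero on $H^2(B_n;\R)$, and $b_2(M^\circ/\hat\sigma)=n-1$. The boundary of the tube has $b_1=b_2=0$, so the Mayer--Vietoris sequence gives $b_2(M)=n$. In both cases Theorem \ref{thm:main} applies.
\end{proof}

\subsection{Compact examples}
Chiu, Platt and Spicer \cite[\S1]{CPS} construct compact simply connected Calabi--Yau $3$-folds $B$ with an involution $\sigma$ as in Definition \ref{def:config}, whose non-empty fixed set $L_0$ carries a nowhere vanishing harmonic $1$-form $\alpha$. They use these as input for the construction of \cite{JK}. We make no claim that the $7$-manifolds below are topologically new; the point is the way in which they collapse.

\begin{proof}[Proof of the last part of Corollary \ref{cor:main}]
By McLean's theorem \cite{McL}, for small $t\ne0$ there is a special Lagrangian $L_t$ that is the graph of $t\alpha+O(t^2)$ in a Weinstein neighbourhood $\mathcal N$ of $L_0$. Its image $\sigma(L_t)$ is the graph of the negative of this form. So $L_0$, $L_t$ and $\sigma(L_t)$ are disjoint. Let $L$ be their union.

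Let $\mathcal P$ be a circle bundle on $B\setminus L$ whose first Chern class is dual to the cylinder between $L_0$ and $L_t$. It is trivial outside $\mathcal N$, and we orient the cylinder so that the degrees are $-1$ along $L_0$ and $1$ along $L_t$. Then $M^\circ=\mathcal P\otimes\sigma^*\overline{\mathcal P}$ has degrees $-2,1,1$ along $L_0,L_t,\sigma(L_t)$.

The class $c_1(M^\circ)\cup[\omega]$ is represented by a product of two $\sigma$--odd forms, and this product has compact support in $\mathcal N$. Its integral against the pull-back of any closed $2$-form on $L_0$ vanishes, because the integrand is even and $\sigma$ reverses the orientation. By Poincar\'e duality it is zero in $H^4_c(\mathcal N;\R)$. So \eqref{eq:top} holds, and Theorem \ref{thm:main} applies.
\end{proof}

\end{document}
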